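# Sharp semirandom thresholds for community detection

Claude

*Autonomous unpublished manuscript*

**Abstract.** A monotone adversary may strengthen ties inside communities and weaken ties between them. Moitra, Perry and Wein showed that such an adversary moves the Kesten–Stigum threshold $\lambda^2=1$, though their shift vanishes as the degree grows. They asked for the true semirandom thresholds. We determine two of them in the Gaussian block model, giving polynomial-time algorithms and matching low-degree lower bounds.

- With two communities, the threshold for efficient detection is $\lambda_*^2=1.666\ldots$, for an explicit constant $\lambda_*$. Exhaustive search succeeds below it, so the adversary creates a statistical–computational gap in a problem that had none.
- With many communities, the threshold for efficient recovery tends to $\lambda^2=4$, and the basic semidefinite program attains it.

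The algorithms also work on sparse graphs of large constant degree. Finally, on sparse graphs the information-theoretic threshold exceeds Kesten–Stigum by a factor bounded away from $1$, uniformly in the degree. This answers a question of Moitra, Perry and Wein in the negative.

## 1. Introduction

### 1.1 Models

Let $\sigma_1,\dots,\sigma_n$ be independent uniform labels in $[q]$, and put $\chi_{ij}=q\mathbf 1[\sigma_i=\sigma_j]-1$. For $q=2$ we use labels $\pm1$, so that $\chi=\sigma\sigma^\top$.

- **Graph model.** Each edge $ij$ is present independently with probability $(d+\lambda\sqrt d\,\chi_{ij})/n$. For $q=2$ and edge probabilities $a/n,b/n$, this gives $\lambda^2=(a-b)^2/(2(a+b))$.
- **Gaussian model.** We observe $Y^0_{ij}=\lambda\chi_{ij}/n+W_{ij}$ for $i\ne j$, where $W$ is a GOE matrix with off-diagonal variance $1/n$. This is the standard large-degree limit of the graph model. For $q=2$ it is $\mathbb Z_2$-synchronization.

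In both models the Kesten–Stigum threshold is $\lambda=1$. Observed matrices have zero diagonal. We let $n\to\infty$ with $q,d,\lambda$ fixed, and "w.h.p." means with probability $1-o(1)$.

A *monotone adversary* [FK] sees the labels and the sample. It may increase entries (add edges) inside communities and decrease entries (delete edges) between them. It may be randomized and has no budget. A joint law of labels and observation is *realizable* if it is within total variation $o(1)$ of the output of some monotone adversary.

*Robust detection* asks for a test that w.h.p. rejects the null model ($\lambda=0$, no adversary) and accepts the output of every adversary. *Robust weak recovery* asks for an estimator $\hat X$ with bounded entries such that $\liminf \mathbb E\langle\hat X,\chi\rangle/n^2>0$ against every adversary. Partial recovery in the sense of [MPW] implies weak recovery, by taking $\hat X=\hat\sigma\hat\sigma^\top$.

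Our computational lower bounds take the following strong form.

**Definition.** A law of $(\sigma,Y)$ is *quiet* if there is $c>0$ such that, for large $n$, all $i\neq j$, and all polynomials $F$ of degree at most $n^c$,
$$\big|\,\mathbb E[F(Y)\mid\sigma_i,\sigma_j]-\mathbb EF(W)\big|\le n^{-c}\,\mathbb E|F(W)|.$$

Applying this to $F-\mathbb EF(W)$, to $F$ and to $F^2$ gives, for $\deg F\le n^c/2$,
$$|\mathbb EF(Y)-\mathbb EF(W)|\le n^{-c}\sqrt{\operatorname{Var}F(W)},\qquad |\mathbb E F(Y)\chi_{ij}|\le 3n^{-c}\sqrt{\mathbb EF(Y)^2}. \tag{1}$$
These are the standard notions of low-degree hardness for detection [HS] and for estimation [SW].

### 1.2 Previous results

For $q=2$ without an adversary, the statistical and computational thresholds both equal $\lambda=1$ [MNS1, MNS2, Mas, PWBM].

Moitra, Perry and Wein [MPW] showed that for each $d>1$, a monotone adversary makes recovery impossible at some $\lambda>1$. Their adversary acts on vertices of degree two, and the gap they prove is exponentially small in $d$. Robust recovery is possible once $\lambda$ exceeds a large constant [MPW, MMV], with optimal error exponents as $\lambda\to\infty$ [FC, LM].

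Without an adversary, semidefinite programming reaches $\lambda=1+o_d(1)$ [MS]. The authors of [MPW] asked whether this carries over to semirandom recovery. More broadly, they asked for semirandom analogues of the classical thresholds.

A sufficiently small linear number of arbitrary edge changes does not prevent recovery above $\lambda=1$ [DdNS, HHMRS]. Brennan and Bresler [BB] proved conditional hardness for semirandom planted dense subgraph, a problem whose recovery version already has a conjectured gap. Błasiok, Buhai, Kothari and Steurer [BBKS] remark that they know of no problem in which a monotone adversary creates a statistical–computational gap.

### 1.3 New results

Let $g\sim N(0,1)$ have distribution function $\Phi$. Let $\mu$ be the solution of
$$\sqrt{\mathbb E(\mu+g)_+^2}=1+\sqrt{1-\Phi(\mu)}.$$
It is unique, since the left side increases from $0$ to $\infty$ and the right side decreases. Call the common value $s$, and set
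$$m=\mathbb E(\mu+g)_+,\qquad \lambda_*=\mu s/m .$$
Numerically, $\mu\approx1.0101$, $s\approx1.3952$, $m\approx1.0919$, $\Phi(\mu)\approx0.8438$ and $\lambda_*\approx1.2908$.

**Theorem 1 (two communities).** Let $q=2$.

(a) If $\lambda>\lambda_*$, robust detection is possible in polynomial time, in the Gaussian model and in the graph model with $d\ge d_0(\lambda)$.

(b) If $\lambda<\lambda_*$, a quiet law is realizable in the Gaussian model. Hence detection and estimation are both low-degree hard.

(c) If $\lambda\ge\lambda_*-0.002$, robust detection is possible by exhaustive search, in the Gaussian model and in the graph model with $d\geq d_0(\lambda)$.

**Theorem 2 (many communities).**

(a) For every $q$ and $\lambda>2$, the basic semidefinite program achieves robust weak recovery, in the Gaussian model and in the graph model with $d\ge d_0(\lambda,q)$.

(b) There is an absolute constant $C$ with the following property. If $\lambda<2-C\sqrt{(\log q)/q}$, then in the Gaussian model some realizable law becomes quiet after a deterministic constant is added to every entry. Hence the estimation bound in (1) holds.

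**Theorem 3 (a uniform information-theoretic gap).** There is an absolute constant $c>0$ such that, for $q=2$ and $\lambda^2<1+c$, robust detection and robust weak recovery are both impossible. This holds in the graph model for every $d\ge2$, and in the Gaussian model.

**Scope.** Theorems 1(b) and 2(b) are unconditional statements about polynomials of degree $n^{\Omega(1)}$, and we prove them only in the Gaussian model. For general polynomial-time algorithms they are evidence of hardness, as is usual for average-case problems. For two communities, the exact information-theoretic threshold remains open, and we locate the threshold for efficient *recovery* only within $[\lambda_*,2]$.

### 1.4 Method

If $\sigma_ix_i\ge0$ for all $i$, monotone changes can only increase $x^\top Y^0x$. The adversary therefore cannot push the top eigenvalue below the value of non-negative PCA. Montanari and Richard [MR] computed this value, and $\lambda_*$ is the point where it crosses the spectral edge $2$.

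The main work is the converse. Below $\lambda_*$ we find a monotone perturbation of rank two that removes every outlying eigenvalue (Section 4). A general hiding theorem (Sections 2 and 3) then shows that a further change of $o(1/n)$ per entry makes the matrix quiet. Section 5 gives the algorithms, and Section 6 proves Theorem 3.

We use Bolthausen's conditioning technique [Bol] and the iteration of [MR]. The idea of planting without creating an outlier comes from work on the hardness of certification [BKW, BBKMW], where the factor $4$ also appears. Theorem 2(a) combines standard arguments [FK, GV, MS].

## 2. A rotation with a planted frame looks uniform

**Lemma 4.** Fix $R$ and put $\tau=n^{-0.95}$. Let $U,V\in\mathbb R^{n\times R}$ have orthonormal columns and rows of squared norm at most $\tau$. Assume also that $\|U^\top\mathbf 1\|^2\le\tau n$. Take independently:

- $O_1$ uniform among orthogonal matrices with $O_1V=U$;
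- $\Pi$ a uniform permutation matrix fixing coordinates $1$ and $2$;
- $S$ a uniform diagonal sign matrix.

Put $O=\Pi O_1S$. For large $n$, every polynomial $F$ of degree $D\le n^{1/200}$ satisfies
$$\Big|\mathbb EF(O)-\int F\Big|\le n^{-1/100}\int|F|,$$
where the integrals are over Haar measure on $O(n)$.

*Proof.* Constants $C$ depend only on $R$.

**Step 1: harmonic decomposition.** Identify $I$ with the tensor $\sum_ie_i\otimes e_i$. A tensor in $(\mathbb R^n)^{\otimes k}$ is *traceless* if it is orthogonal to every tensor that has a factor $I$ in two of its positions. Let $H$ be the orthogonal projection onto traceless tensors. It commutes with the action of $O(n)$.

Let $\mathcal E_k$ be the span of the matrix coefficients of the irreducible representations that occur in $(\mathbb R^n)^{\otimes k}$ but in no lower tensor power. These representations have dimension at most $n^k$. They occur in the range of $H$, because the kernel of $H$ is a sum of copies of $(\mathbb R^n)^{\otimes(k-2)}$. Polynomials of degree at most $D$ on $O(n)$ form the orthogonal sum $\bigoplus_{k\le D}\mathcal E_k$.

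Let $L_k\in\mathcal E_k$ represent the functional $f\mapsto\mathbb Ef(O)$ on $\mathcal E_k$. By the Peter–Weyl theorem,
$$\mathbb EF(O)-\int F=\sum_{k=1}^D\int L_kF,\qquad \|L_k\|_2\le n^{k/2}\,\|H\,\mathbb EO^{\otimes k}\|_F. \tag{2}$$

**Step 2: factorization.** Let $P_\Pi$, $P_S$ and $P_V$ be the projections that average a tensor over the permutations, over the signs, and over the stabilizer of $V$. For any fixed orthogonal $O_0$ with $O_0V=U$,
$$\mathbb EO^{\otimes k}=P_\Pi O_0^{\otimes k}P_VP_S.$$
By the first fundamental theorem for $O(n-R)$ [Weyl], the range of $P_V$ is spanned by tensor products, in any arrangement, of columns of $V$ and copies of $I-VV^\top$. Since $H$ kills factors $I$, the operator $HP_V$ is the orthogonal projection onto the range of $HV^{\otimes k}$.

Put $G=(V^{\otimes k})^\top HV^{\otimes k}$. We claim that $G\succeq2^{-k}I$. Choose an orthonormal frame $V'$ orthogonal to $V$, and put $Z=V+iV'$. Then $Z^\top Z=0$, so $Z^{\otimes k}a$ is traceless for every real $a$. This tensor has norm $2^{k/2}\|a\|$, and its inner product with $V^{\otimes k}a$ is $\|a\|^2$. Hence $\|HV^{\otimes k}a\|\ge2^{-k/2}\|a\|$, as claimed.

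It follows that $H\mathbb EO^{\otimes k}=(HP_\Pi U^{\otimes k})\,G^{-1}(HP_SV^{\otimes k})^\top$. Therefore
$$\|H\mathbb EO^{\otimes k}\|_F\le2^k\,\|HP_\Pi U^{\otimes k}\|_F\,\|P_SV^{\otimes k}\|_F. \tag{3}$$

**Step 3: the signs.** Write $V_i$ for the rows of $V$. Khintchine's inequality gives
$$\|P_SV^{\otimes k}\|_F^2=\mathbb E\Big(\sum_iS_{ii}\|V_i\|^2\Big)^k\le(kR\tau)^{k/2}. \tag{4}$$

**Step 4: the permutations.** Let $P$ project onto $\operatorname{span}(e_1,e_2,\mathbf 1)$. For a column $u$ of $U$ we have $\|Pu\|\le2\sqrt\tau$, and all entries of $P^\perp u$ are at most $2\sqrt\tau$ in absolute value.

Expand a column $u_1\otimes\dots\otimes u_k$ of $U^{\otimes k}$ into $2^k$ terms, according to the set $J$ of positions that carry $P^\perp u_j$. The other factors $Pu_j$ are fixed by $\Pi$.

The average of $\bigotimes_{j\in J}P^\perp u_j$ is supported on $\{3,\dots,n\}^J$. Each of its entries depends only on which indices coincide. By Möbius inversion over the partitions $\pi$ of $J$, it equals
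$$\sum_\pi c_\pi\bigotimes_{b\in\pi}\Big(\sum_{i\ge3}e_i^{\otimes b}\Big),\qquad \sum_\pi|c_\pi|\le k^{3k}(2\sqrt\tau)^{|J|}.$$
Applying $P^\perp$ in every position leaves this average unchanged. It acts on the blocks as follows.

- A block of size one becomes $0$.
- A block of size two becomes $I-P$. Under $H$ we may replace it by $-P$, which has norm $\sqrt3$.
- A larger block has norm at most $\sqrt n$. There are at most $k/3$ such blocks.

Hence $\|HP_\Pi U^{\otimes k}\|_F\le(Ck^3\tau^{1/2}n^{1/6})^k$. Together with (2)–(4), this gives
$$\|L_k\|_2\le(Ck^4n^{2/3}\tau^{3/4})^k\le(Ck^4n^{-0.045})^k. \tag{5}$$

**Step 5: passing to $L^1$.** In the Hilbert–Schmidt metric, $SO(n)$ has Ricci curvature $\kappa=(n-2)/4$. By the Bakry–Émery criterion [BGL], $\|e^{t\Delta}f\|_r\le\|f\|_2$ whenever $e^{2\kappa t}\ge r-1$. On polynomials of degree at most $k$, the eigenvalues of the Casimir operator $-\Delta$ are at most $k(n+k-2)/2$. Treating the two components of $O(n)$ separately, we obtain
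$$\|f\|_r\le\sqrt2\,r^{2k}\|f\|_2\qquad(\deg f\le k\le n-2,\ r\ge2).$$

The case $r=4$ and the inequality $\|F\|_2^3\le\|F\|_1\|F\|_4^2$ give $\|F\|_2\le2\cdot4^{4D}\|F\|_1$. Now take $r=2D$, with conjugate exponent $r'$. Then
$$\|F\|_{r'}\le\|F\|_1^{1-1/D}\|F\|_2^{1/D}\le512\|F\|_1.$$
By Hölder's inequality and (5), the sum in (2) is at most $\|F\|_1\sum_{k\ge1}(CD^6n^{-0.045})^k$ in absolute value. Since $D^6\le n^{0.03}$, the lemma follows. ∎

## 3. The hiding theorem

### 3.1 Query schemes

Our adversaries compute finitely many adaptively chosen products $Wx$, and then add a low-rank matrix built from the answers. We first describe this from the viewpoint of one vertex.

Let $\omega=(\sigma,\xi_1,\dots,\xi_T)$, where $\sigma$ is one uniform label and the $\xi_t$ are independent standard Gaussians. A *scheme* is a list of orthonormal, mean-zero random variables $\psi_1,\dots,\psi_T$. Each $\psi_t$ must be a function of $(\sigma,\xi_1,\dots,\xi_{t-1})$ with at most linear growth. The scheme does not depend on $n$.

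Let $\mathcal Q=\operatorname{span}(\psi_t)$, and write $\xi(\sum a_t\psi_t)=\sum a_t\xi_t$. Define $N:\mathcal Q\to\mathcal Q$ by
$$\langle Ny,x\rangle=\mathbb E[y\,\xi(x)].$$
Its matrix $N_{tr}=\mathbb E[\xi_t\psi_r]$ is strictly upper triangular.

A symmetric operator $K$ on $\mathcal Q$ has kernel $K(\omega,\omega')=\sum K_{tr}\psi_t(\omega)\psi_r(\omega')$. We call $K$ *admissible* if
$$K\prec(I-N)(I-N)^\top\quad\text{and}\quad-K\prec(I+N)(I+N)^\top. \tag{6}$$

**Running a scheme on $W$.** We build a point $\omega_i$ for each vertex, starting from its label. Boldface denotes evaluation at these points, so $\mathbf x=(x(\omega_i))_{i\le n}$.

At step $t$, let $u_t$ be the unit vector obtained from $\boldsymbol\psi_t$ by Gram–Schmidt against $u_1,\dots,u_{t-1}$. In the degenerate case, choose a unit vector orthogonal to them by a fixed rule. Let $P_t$ project onto $\operatorname{span}(u_1,\dots,u_t)$. With a fresh $\zeta_t\sim N(0,I_n)$, set
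$$\boldsymbol\xi_t=\sqrt n\,P_t^\perp Wu_t+P_t\zeta_t .$$
The *transcript* $\mathcal T$ records the labels, the vectors $\boldsymbol\xi_t$ and the numbers $u_t^\top Wu_t$.

By induction and rotation invariance, given the first $t-1$ steps, the three objects $u_t^\top Wu_t$, $\boldsymbol\xi_t$ and $P_t^\perp WP_t^\perp$ are independent. Their laws are $N(0,2/n)$, $N(0,I_n)$, and GOE with variance $1/n$ on the range of $P_t^\perp$. So the $\omega_i$ are independent copies of $\omega$.

In an orthonormal basis beginning with $u_1,\dots,u_T$, write
$$W=\begin{pmatrix}A&B^\top\\B&W'\end{pmatrix}.$$
Given $\mathcal T$, the block $W'$ is GOE with variance $1/n$. For $r>t$ we have $A_{tr}=\langle u_r,\boldsymbol\xi_t\rangle/\sqrt n$, and the columns of $B$ are $P_T^\perp\boldsymbol\xi_t/\sqrt n$. The law of large numbers gives, in probability,
$$A\to N+N^\top,\qquad B^\top B\to I-NN^\top. \tag{7}$$

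### 3.2 Statement and proof

**Theorem 5.** Fix a scheme and an admissible $K$. There is a coupling of the labels $\sigma$, a GOE matrix $W$ independent of $\sigma$, points $\omega_i$ with labels $\sigma_i$, and a symmetric matrix $Y$, such that $(\sigma,Y)$ is quiet and w.h.p.
$$\max_{i\ne j}\big|n(Y_{ij}-W_{ij})-K(\omega_i,\omega_j)\big|=o(1).$$

*Proof.* Run the scheme, and put $\mathbf K_{ij}=K(\omega_i,\omega_j)/n$ and $X=W+\mathbf K$. In the basis above, $\mathbf K$ is supported on the first block, where it converges to $K$.

We use a weak form of eigenvalue rigidity [EYY]: w.h.p. every ordered eigenvalue $\lambda_i(W)$ is within $n^{-1/2}$ of the corresponding semicircle quantile $\gamma_i$. The same holds for $W'$. The quantiles satisfy $|\gamma_i-\gamma_j|\le C(|i-j|/n)^{2/3}$.

**Step 1: $X$ has no outliers.** Let $z=2+n^{-0.1}$. By rigidity, w.h.p. both matrices $(z\mp W')^{-1}$ are positive definite, with norm $O(n^{0.1})$ and normalized trace $1+o(1)$. Since $W'$ is rotation invariant given $B$, concentration on the sphere gives
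$$B^\top(z\mp W')^{-1}B=B^\top B+o(1).$$
By (7), the Schur complement of $z\mp W'$ in $z\mp X$ converges to
$$2I\mp(N+N^\top+K)-(I-NN^\top)=(I\mp N)(I\mp N)^\top\mp K\succ0.$$
Thus $\|X\|\le2+n^{-0.1}$ w.h.p.

**Step 2: restore the spectrum.** Let $w_i$ be the ordered eigenvectors of $X$, and put $X_1=\sum_i\lambda_i(W)w_iw_i^\top$. Since $\mathbf K$ has rank at most $T$, interlacing, rigidity and Step 1 give
$$\max_i|\lambda_i(X)-\lambda_i(W)|=O(n^{-0.1}).$$
By Lidskii's inequality, $\sum_i|\lambda_i(X)-\lambda_i(W)|$ is at most the nuclear norm of $\mathbf K$, which is $O(1)$. Hence $\|X_1-X\|_F=O(n^{-0.05})$.

**Step 3: spread the hidden vectors over many eigenvectors.** Let $\mathcal U$ be the span of all $u_t$ and $\boldsymbol\xi_t$. W.h.p. it consists of the evaluations of the fixed space $\operatorname{span}(\psi_t,\xi_t)$ of mean-zero subgaussian variables. Let $R$ be the dimension of that space. Its empirical Gram matrix converges, so w.h.p. $\mathcal U$ has an orthonormal basis $U\in\mathbb R^{n\times R}$ with
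$$\max_i\|U_i\|^2\le C(\log n)/n,\qquad\|U^\top\mathbf 1\|^2\le\log n. \tag{8}$$

Split $[n]$ into intervals $b$ of length $\Theta(n^{0.96})$, and let $E_b=\operatorname{span}(w_i:i\in b)$. Inside $E_b$, take the first $R$ discrete cosine vectors in the basis $(w_i)$. They are orthonormal, with coordinates at most $\sqrt{2/|b|}$ in absolute value. Some product $O_b$ of at most $R$ reflections of $E_b$ maps the projection of $\mathcal U$ onto $E_b$ into their span.

Put $O_*=\bigoplus_bO_b$ and $X_2=O_*^\top X_1O_*$. Write $X_2=O_0\Lambda O_0^\top$, where $O_0$ has columns $O_*^\top w_i$ and $\Lambda=\operatorname{diag}(\lambda_i(W))$. By construction, the rows of $V=O_0^\top U$ have squared norm $O(n^{-0.96})$.

Let $\delta_b$ be the diameter of $\{\lambda_i(W):i\in b\}$. Then $\max_b\delta_b=O(n^{-0.026})$ and $\sum_b\delta_b=O(1)$. Since $\|O_b-I\|_F\le2\sqrt R$, we get $\|X_2-X_1\|_F^2\le16R\sum_b\delta_b^2$. So w.h.p.
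$$\|X_2-X\|_F\le n^{-0.01}. \tag{9}$$
Call $(\mathcal T,W)$ *good* if $\dim\mathcal U=R$ and both (8) and (9) hold.

**Step 4: make the correction entrywise small.** Let $O$ be uniform among the orthogonal matrices that fix $\mathcal U$ pointwise. Put $\widetilde W=OWO^\top$. By the block form of $W$, the pair $(\mathcal T,\widetilde W)$ has the same law as $(\mathcal T,W)$. Also $O\mathbf KO^\top=\mathbf K$.

On the good event put $Y=OX_2O^\top$. Otherwise let $Y$ be an independent uniform conjugate of $\Lambda$. On the good event,
$$Y-\widetilde W-\mathbf K=OMO^\top,\qquad M=X_2-X.$$

We use the following standard fact. Let $w$ be uniform on a centered sphere of radius at most $1$ in a subspace of dimension at least $n/2$. Then any fixed matrix $M'$ satisfies $\|M'w\|\le C\|M'\|_F\sqrt{(\log n)/n}$ with probability at least $1-n^{-3}$.

Fix $i\ne j$, and let $a=O^\top e_i$ and $a'=O^\top e_j$. By (8), $a$ is the sum of such a $w$ and a fixed vector of norm $O(\sqrt{(\log n)/n})$. The same holds for $a'$ given $a$, because the components of $e_i$ and $e_j$ orthogonal to $\mathcal U$ have inner product $O((\log n)/n)$. Apply the fact first to $M$ and then to $(Ma)^\top$. This gives
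$$|a^\top Ma'|=O(n^{-1.01}\log n)$$
with probability at least $1-2n^{-3}$. A union bound proves the entrywise estimate, with $\widetilde W$ in the role of $W$.

**Step 5: quietness.** Relabel the vertices in all objects by an independent uniform permutation. This preserves the law of $(\sigma,\widetilde W)$ and the entrywise estimate. By exchangeability, it now suffices to check quietness for the pair $1,2$.

Write the permutation as $\Pi\Pi_0$, where $\Pi_0$ is uniform and $\Pi$ is uniform among permutations fixing $1$ and $2$. Condition on $(\mathcal T,W,\Pi_0)$. This determines $\Lambda$ and the final labels of vertices $1$ and $2$.

On the good event, $O_1=\Pi_0OO_0$ is uniform subject to $O_1V=\Pi_0U$. For every sign matrix $S$, the final matrix equals $(\Pi O_1S)\Lambda(\Pi O_1S)^\top$. If $\deg F\le n^{1/250}$, Lemma 4 therefore gives
$$\Big|\mathbb E[F(Y)\mid\mathcal T,W,\Pi_0]-\int F(Q\Lambda Q^\top)\,dQ\Big|\le n^{-1/100}\int|F(Q\Lambda Q^\top)|\,dQ .$$
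Off the good event, the left side is zero. Finally, $\Lambda$ has the GOE eigenvalue law and is independent of the labels. Averaging conditionally on the labels of $1$ and $2$ proves quietness. ∎

## 4. The adversaries

If $Y$ can be coupled to $(\sigma,Y^0)$ so that w.h.p. it is a monotone modification of $Y^0$, then its law is realizable. Indeed, the adversary samples $Y$ from its conditional law, and outputs $Y^0$ if the sample is not monotone.

### 4.1 Proof of Theorem 1(b)

Write $\Phi=\Phi(\mu)$ and $\rho=\Phi/s$. Gaussian integration by parts gives $s^2=\mu m+\Phi$. Together with the definition of $\mu$, this yields
$$1<s<2,\qquad1-\Phi=(s-1)^2,\qquad\rho=2-s,\qquad\mu m=2s(s-1). \tag{10}$$

**The scheme.** Fix a large integer $\ell$ and write $y_-=\max(-y,0)$. For $1\le t\le\ell$, define successively
$$x_0=s\sigma,\qquad Z_t=\sigma\,\xi(x_{t-1})/s,\qquad x_t=\sigma(\mu+Z_t)_+,\qquad h=s\sigma(\mu+Z_\ell)_- .$$
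As each of $x_0,\dots,x_\ell,h$ is defined, we append to the scheme its normalized component orthogonal to the earlier ones, if that component is nonzero.

The variables $\sigma\xi_1,\sigma\xi_2,\dots$ are independent standard Gaussians, independent of $\sigma$. Every $\psi_t$ is $\sigma$ times a function of them, so it has mean zero. By induction, $Z_t\sim N(0,1)$ and $\|x_t\|=s$. Moreover,
$$\|x_{t+1}-x_t\|\le\|Z_{t+1}-Z_t\|=\|x_t-x_{t-1}\|/s, \tag{11}$$
so these differences decay geometrically.

For Lipschitz $\varphi$ and $y\in\mathcal Q$, integration by parts gives
$$\mathbb E[\sigma\varphi(Z_t)\,\xi(y)]=\mathbb E\varphi'(g)\,\langle x_{t-1},y\rangle/s.$$
Therefore
$$N\sigma=0,\qquad Nx_t=\rho x_{t-1},\qquad Nh=-(s-1)^2x_{\ell-1}. \tag{12}$$

**The kernel.** Choose $\lambda<\lambda'<\lambda_*$, and set
$$k=\frac{\lambda'}2\sigma+\frac hm,\qquad K(\omega,\omega')=k(\omega)\sigma'+\sigma k(\omega').$$
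Since $\sigma h\ge0$, we have $\sigma\sigma'K(\omega,\omega')\ge\lambda'$. If $K$ is admissible, Theorem 5 gives a quiet $Y$ such that w.h.p., for all $i\neq j$,
$$n\,\sigma_i\sigma_j(Y_{ij}-Y^0_{ij})\ge\lambda'-\lambda-o(1)>0 .$$
So it remains only to check (6).

**Admissibility.** Put $h_\pm=(I\mp N)^{-1}h$ and $k_\pm=(I\mp N)^{-1}k=\frac{\lambda'}2\sigma+h_\pm/m$. Let
$$a_\pm=\langle k_\pm,\sigma\rangle,\qquad b_\pm=\|k_\pm-a_\pm\sigma\|.$$
Condition (6) says that $\pm(k_\pm\otimes\sigma+\sigma\otimes k_\pm)\prec I$. The largest eigenvalue of the left side is $\pm a_\pm+(a_\pm^2+b_\pm^2)^{1/2}$. So it suffices to show that
$$\pm2a_\pm+b_\pm^2<1. \tag{13}$$

Sum the Neumann series using (10)–(12). Up to errors whose norms vanish as $\ell\to\infty$,
$$h_+\approx h-(s-1)x_\ell,\qquad h_-\approx h+\frac{(s-1)^2}{3-s}\,x_\ell .$$
Directly from the definitions,
$$\langle h,x_\ell\rangle=0,\quad\langle x_\ell,\sigma\rangle=m,\quad\langle h,\sigma\rangle=s(m-\mu),\quad\|h\|^2=s^2(1+\mu^2-s^2).$$
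Using (10) and $\mu s=m\lambda_*$, we find
$$\langle h_+,\sigma\rangle\to m(1-\lambda_*),\qquad\|h_+\|^2\to s^2(\mu^2+2-2s)=m^2\lambda_*(\lambda_*-1).$$
Hence $b_+^2\to\lambda_*-1$, and
$$2a_++b_+^2\to1+\lambda'-\lambda_*<1.$$

For the other sign, $\lim a_->0$. Since $s-1<3-s$, we also have
$$\lim b_-^2\le\lim\|h_-\|^2/m^2\le\lim\|h_+\|^2/m^2=\lambda_*(\lambda_*-1)<1.$$
So (13) holds for large $\ell$. ∎

### 4.2 Proof of Theorem 2(b)

The adversary cancels almost all of the noise in the total weight from each vertex to each community. This makes the planted partition nearly equitable, as in [BBKMW]. For large $q$, doing so monotonically adds very little signal.

Let $v_1,\dots,v_q\in\mathbb R^{q-1}$ form a regular simplex with $\langle v_a,v_b\rangle=q\mathbf 1[a=b]-1$. Then $v_\sigma$ has mean zero and identity covariance. Put $\xi=(\xi_1,\dots,\xi_{q-1})$, $t=2\sqrt{q\log q}$, and
$$\eta=\xi\cdot\mathbf 1\big[\max_a|\langle\xi,v_a\rangle|\le t\big].$$
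The symmetry group of the simplex acts irreducibly, so $\mathbb E\eta\eta^\top=\mathbb E\eta\xi^\top=\beta I$ for some $\beta>0$. The indicator vanishes with probability at most $2/q$. By Cauchy–Schwarz, $\beta\ge1-\sqrt{6/q}$.

Take the scheme consisting of the coordinates of $v_\sigma$, followed by those of $\eta/\sqrt\beta$. Put $\lambda'=\lambda+5t/(q-1)$ and
$$K(\omega,\omega')=\lambda'\langle v_\sigma,v_{\sigma'}\rangle-\langle\eta,v_{\sigma'}\rangle-\langle v_\sigma,\eta'\rangle .$$
In blocks of size $q-1$,
$$N=\begin{pmatrix}0&\sqrt\beta\\0&0\end{pmatrix},\qquad K=\begin{pmatrix}\lambda'&-\sqrt\beta\\-\sqrt\beta&0\end{pmatrix},$$
and so
$$(I\mp N)(I\mp N)^\top\mp K=\begin{pmatrix}1+\beta\mp\lambda'&0\\0&1\end{pmatrix}.$$
Thus $K$ is admissible when $\lambda'<1+\beta$. This holds under the hypothesis of the theorem, for a suitable $C$.

Let $Y$ be given by Theorem 5, and put $Y'_{ij}=Y_{ij}-2t/n$. W.h.p., uniformly in $i\ne j$,
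$$n(Y'_{ij}-Y^0_{ij})=\frac{5t}{q-1}\chi_{ij}-\big[\langle\eta_i,v_{\sigma_j}\rangle+\langle v_{\sigma_i},\eta_j\rangle+2t\big]+o(1).$$
The bracket lies in $[0,4t]$. So the right side is positive when $\chi_{ij}=q-1$ and negative when $\chi_{ij}=-1$. Hence $(\sigma,Y')$ is realizable. The estimation bound in (1) is unaffected by a deterministic shift. ∎

## 5. The algorithms

### 5.1 From matrices to sparse graphs

For a graph with adjacency matrix $A$, put $H_{ij}=(A_{ij}-d/n)/\sqrt d$ for $i\neq j$. Write $H^0$ for this matrix before the adversary acts. In this subsection, expectations are conditional on the labels. Both lemmas follow the approach of [DMS, MS].

**Lemma 6.** Fix a finite set $\mathcal A\subset\mathbb R$. Let $\mathcal X\subset\mathcal A^n$ be nonempty and let $b:\mathcal X\to\mathbb R$, where both may depend on the labels. Put $\Gamma(M)=\max_{x\in\mathcal X}(x^\top Mx-b(x))$. Then for large $d$, w.h.p.
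$$\Gamma(Y^0)=\mathbb E\Gamma(Y^0)+o(n),\qquad|\Gamma(H^0)-\mathbb E\Gamma(Y^0)|\le Cnd^{-1/6},$$
where $C=C(\mathcal A,\lambda,q)$.

*Proof.* The function $\Gamma$ is $O(1)$-Lipschitz in each entry, and the entries have variance $O(1/n)$. By Efron–Stein, $\Gamma(Y^0)$ and $\Gamma(H^0)$ have variance $O(n)$. It remains to compare their means.

Replace the maximum by $\beta^{-1}\log\sum_xe^{\beta(\cdot)}$, at a cost of $O(n/\beta)$. The second and third derivatives of this function in one entry are $O(\beta)$ and $O(\beta^2)$. The entries $H^0_{ij}$ and $Y^0_{ij}$ have equal means. The difference of their variances and their third absolute moments are all $O(1/(n\sqrt d))$. Replacing entries one at a time changes the mean by $O(n(\beta+\beta^2)/\sqrt d)$ in total. Take $\beta=d^{1/6}$. ∎

**Lemma 7.** For $\epsilon>0$ and $d\ge d_0(\epsilon,\lambda,q)$, w.h.p. every $X\succeq0$ with diagonal entries at most $1$ satisfies
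$$\langle H^0-\mathbb EH^0-2I,X\rangle\le\epsilon n.$$

*Proof.* Put $M=H^0-\mathbb EH^0-2I$. Bernstein's inequality and a union bound give $\max_{x,y\in\{\pm1\}^n}x^\top My\le C_0n$ w.h.p., with $C_0$ independent of $d$.

Let $y\sim N(0,X)$. Round its coordinates to a finite set $\mathcal A=\mathcal A(\delta)$, obtaining $x$ with $\mathbb E(y_i-x_i)^2\le\delta^2\le1$. By Grothendieck's inequality,
$$\langle M,X\rangle-\mathbb E_y\,x^\top Mx=\sum_{i,j}M_{ij}\,\mathbb E_y(y_i-x_i)(y_j+x_j)\le6C_0\delta n .$$
Since $\|W\|\le2+o(1)$ and $\max_i|W_{ii}|=o(1)$ w.h.p., Lemma 6 gives $\max_{x\in\mathcal A^n}x^\top Mx\le Cnd^{-1/6}+o(n)$. Choose $\delta$ small and then $d$ large. ∎

### 5.2 Proof of Theorem 1(a) and (c)

Call $x$ *aligned* if $\sigma_ix_i\ge0$ for all $i$, and *sparse* if it has at most $0.85n$ nonzero entries.

**Lemma 8.** Let $z<2+(\lambda-\lambda_*)m^2/s^2$. There are $c>0$ and a finite set $\mathcal A\subset[-1,1]$ such that, w.h.p., some sparse $x\in\mathcal A^n$ satisfies
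$$x^\top(Y-zI)x\ge cn$$
for every monotone modification $Y$ of $Y^0$. The same holds for $H$, with the same $c$ and $\mathcal A$, for all large $d$.

*Proof.* Run the scheme of Section 4.1 and take $\mathbf x=\mathbf x_\ell$. This vector is aligned, and it is sparse w.h.p. because $\Phi<0.85$. By (7) and (12),
$$\frac{\mathbf x^\top Y^0\mathbf x}{\|\mathbf x\|^2}\to\frac{2\rho\langle x_{\ell-1},x_\ell\rangle+\lambda m^2}{s^2}.$$
As $\ell\to\infty$, this limit tends to $2\rho+\lambda m^2/s^2$. By (10), that equals $2+(\lambda-\lambda_*)m^2/s^2$.

Fix $\ell$ large. Round $\mathbf x$ towards zero to a sufficiently fine and wide finite grid, and rescale. Since $\|Y^0\|=O(1)$, we obtain an aligned sparse $x\in\mathcal A^n$ with $x^\top(Y^0-zI)x\ge2cn$ for some $c>0$.

Apply Lemma 6 with $\mathcal X$ the set of aligned sparse vectors. It gives such a vector for $H^0$, with value at least $cn$. Finally, monotone changes cannot decrease the quadratic form of an aligned vector. ∎

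**Part (a).** Take $z=2$ in Lemma 8.

In the Gaussian model, the top eigenvalue is then at least $2+c$ against every adversary. Under the null it is $2+o(1)$.

In the graph model, compute
$$\max\{\langle H-2I,X\rangle:X\succeq0,\ X_{ii}\le1\}.$$
This is at least $cn$ against every adversary. By Lemma 7, it is at most $cn/2$ under the null when $d$ is large. ∎

**Part (c).** Take $z=2-0.0015$. Since $m^2/s^2<0.62$, Lemma 8 applies whenever $\lambda\ge\lambda_*-0.002$. The test maximizes $x^\top(Y-zI)x$ over sparse $x\in\mathcal A^n$, and accepts if the result exceeds $cn/2$. We must show that it rejects the null.

For unit vectors $x,y$ we have $\mathbb E(x^\top Wx-y^\top Wy)^2\le4\|x-y\|^2/n$. Let $\zeta\sim N(0,I_n)$. By the Sudakov–Fernique inequality, with maxima over sparse unit vectors,
$$\mathbb E\max_xx^\top Wx\le\frac2{\sqrt n}\,\mathbb E\max_x\langle\zeta,x\rangle\to2\Big(1-\int_0^{0.15}Q(u)^2\,du\Big)^{1/2}.$$
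Here $Q$ is the quantile function of $|g|$, and $Q(u)\ge u\sqrt{\pi/2}$. So the integral exceeds $0.0017$, and the limit is less than $z$.

By Gaussian concentration, the test statistic is w.h.p. nonpositive under the null. For graphs, Lemma 6 bounds it by $O(nd^{-1/6})$. ∎

### 5.3 Proof of Theorem 2(a)

Let $\hat X$ maximize $\langle Y,X\rangle$ subject to $X\succeq0$, $X_{ii}=q-1$ and $X_{ij}\ge-1$. The matrix $\chi$ is feasible, and every feasible matrix has entries in $[-1,q-1]$. Monotonicity therefore gives $\langle Y-Y^0,\hat X-\chi\rangle\le0$. So w.h.p.
$$\langle Y^0,\hat X\rangle\ge\langle Y^0,\chi\rangle=\lambda(q-1)n+o(n).$$

For any fixed $\epsilon>0$, the noise contributes at most $(2+\epsilon)(q-1)n$ to the left side. In the Gaussian model this follows from $\|W\|\le2+o(1)$. For graphs, with $H$ in place of $Y$, it follows from Lemma 7. Hence
$$\langle\chi,\hat X\rangle\ge\Big(1-\frac{2+\epsilon}\lambda-o(1)\Big)(q-1)n^2 .$$
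Take $\epsilon<\lambda-2$. ∎

## 6. Proof of Theorem 3

The adversary helps some of the vertices whose neighbors lie mostly in the wrong community. This lowers the correlation between the labels of two neighbors of such a vertex, and so extends the degree-two construction of [MPW] to all degrees. We analyze it by a second moment computation, in the style of [BMNN].

The adversary can always raise $\lambda$, so assume $1\le\lambda\le1.1$. We treat graphs first, and put $\theta=\lambda/\sqrt d\le0.78$.

We may give each pair a Poisson number of edges with mean $d(1+\theta\sigma_i\sigma_j)/n$. Collapsing multiple edges preserves monotonicity. The collapsed graph is within total variation $o(1)$ of the original model, because the squared Hellinger distance per pair is $O(n^{-3})$. The same applies to the null law $\mathbb Q$.

### 6.1 The adversary

Let $B$ consist of the first $\lfloor\epsilon n\rfloor$ vertices, for a small constant $\epsilon$ chosen below. From the remaining vertices, remove a uniformly random subset $R$ of the majority community, of the size that leaves an exactly balanced set $A$. By Chebyshev's inequality, $\Pr(|R|>M\sqrt n)\le M^{-2}$.

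Fix $M$, and condition on $R$ and its labels, with $|R|\le M\sqrt n$. Then $\sigma_A$ is uniform among balanced labelings, and $\sigma_B$ is independent and uniform. Also $\alpha:=|A|/n\to1-\epsilon$.

Each $v\in B$ has $k\sim\operatorname{Pois}(\alpha d)$ edges to $A$. List their endpoints $j_1,\dots,j_k$ in random order. The signs $y_i=\sigma_v\sigma_{j_i}$ are independent with mean $\theta$. Put $S=\sum_iy_i$.

> If $k\ge1+d/2$ and $S<0$, choose $\lfloor|S|/4\rfloor$ of the edges with $y_i=-1$ uniformly. Replace each by an edge from $v$ to a uniform vertex of $A$ in the community of $v$.

Let $S'$ be the new sum. Given $k$, the new list has a density $f_k(y_1,\dots,y_k)$ with respect to the uniform list, and $f_k$ is a symmetric function of the signs.

### 6.2 Fourier weights

Let $w_j$ be the Fourier weight of $f_k$ at level $j$, averaged over $k$. Then $w_0=1$. We claim that for an absolute constant $\gamma\in(0,1]$ and all $\alpha\in[0.9,1]$,
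$$\sum_jw_j\le8,\qquad2w_2\le\lambda^4-\gamma. \tag{14}$$

*First bound.* When $S'>0$, $f_k$ equals the original density $\prod_i(1+\theta y_i)$. A value $S'\le0$ has at most two preimages $S$, and they satisfy $S\le S'$. Each preimage has original density at most $1$, and null probability at most that of $S'$. So $f_k\le2$ when $S'\le0$. Hence
$$\sum_jw_j\le4+\mathbb E(1+\theta^2)^k=4+e^{\alpha\lambda^2}\le8.$$

*Second bound.* Put $\Delta_k=\mathbb E[S^2-S'^2\mid k]$. Then $0\le\Delta_k\le\mathbb E[S^2;S<0\mid k]\le k/2$. Each level-two coefficient of $f_k$ equals
$$c_k=\theta^2-\frac{\Delta_k}{k(k-1)}.$$
The adversary acts only when $2(k-1)\ge d$, and $\theta^2\ge1/d$. So $0\le c_k\le\theta^2$, and therefore
$$2w_2=\mathbb E\,k(k-1)c_k^2\le\theta^2\,\mathbb E\,k(k-1)c_k\le\lambda^4-\mathbb E\Delta_k/d .$$

It remains to bound $\mathbb E\Delta_k/d$ below uniformly. For $d$ in a bounded range, use the event that $k=\lceil d\rceil+4$ and $S=-k$. For large $d$, the central limit theorem shows that the event $\{k\ge1+d/2,\ S\le-\sqrt d\}$ has probability bounded below. On this event $S^2-S'^2\ge d/2$. This proves (14).

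*The Gaussian model.* Here put
$$S=\alpha^{-1/2}\sigma_v\sum_{j\in A}Y^0_{vj}\sigma_j\sim N(\lambda\sqrt\alpha,1).$$
If $S<0$, add the same positive multiple of $\sigma_v\sigma_j$ to each of these entries, so that $S'=S/2$. The density of the row with respect to the null is a function of $S'$. It is unchanged for $S'>0$ and at most $2$ for $S'<0$.

Let $w_j$ be its Hermite weights. The first bound in (14) follows as before. For the second,
$$2w_2=(\mathbb ES'^2-1)^2=(\alpha\lambda^2-\Delta)^2,\qquad\Delta=\tfrac34\mathbb E[S^2;S<0].$$
After decreasing $\gamma$ if necessary, $\Delta\in[\gamma,3/8]$. So (14) holds again. The rest of the proof is identical in the two models.

### 6.3 The second moment

Set $\epsilon=\gamma/300$ and $\Lambda=1+\epsilon^2$, and assume $\lambda^2<\Lambda$. This will prove the theorem with $c=\epsilon^2$.

Let $L_\sigma$ be the density of the modified observation, given $\sigma$, with respect to $\mathbb Q$. Take two conditionally independent labelings $\sigma,\sigma'$, and put
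$$\tau_i=\sigma_i\sigma_i',\qquad X_A=\sum_{i\in A}\tau_i=\alpha nr,\qquad X_B=\sum_{i\in B}\tau_i .$$
Let $\kappa(r)=\sum_jw_jr^j$. Both labelings are balanced on $A$. So under $\mathbb Q$, the two sets of signs seen by $v$ (or the two Gaussian sums) are centered, with correlation $\tau_vr$. Hence
$$\mathbb E_{\mathbb Q}L_\sigma L_{\sigma'}=\exp\Big(\frac{\lambda^2}n{\sum}'\tau_i\tau_j\Big)\prod_{v\in B}\kappa(\tau_vr).$$
Here ${\sum}'$ runs over the pairs that do not join $A$ to $B$, and
$$2{\sum}'\tau_i\tau_j=X_A^2+X_B^2+2|R|(X_A+X_B)+|R|^2-n .$$
Since $\lambda^2<\Lambda$ and $|R|\le M\sqrt n$, it follows that
$$\Big(1+\frac{\langle\sigma,\sigma'\rangle^2}n\Big)\mathbb E_{\mathbb Q}L_\sigma L_{\sigma'}\le C_{M,\lambda}\,e^{\Lambda(X_A^2+X_B^2)/2n}\prod_{v\in B}\kappa(\tau_vr). \tag{15}$$
We show that the right side has bounded expectation.

*Averaging over $B$.* Write $e^{\Lambda X_B^2/2n}=\mathbb E_ge^{tX_B}$ with $t=g\sqrt{\Lambda/n}$. By (14), the even and odd parts of $\kappa$ satisfy $1\le\kappa_e\le1+w_2r^2+8r^4$ and $|\kappa_o|\le8|r|$. Averaging over one $\tau_v$ therefore gives
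$$\kappa_e\cosh t+\kappa_o\sinh t\le\exp\big(w_2r^2+8r^4+t^2/2+8|rt|\big).$$
Multiply over $v\in B$, and use $8\epsilon n|rt|\le g^2/4+71\epsilon^2nr^2$. The integral over $g$ is then bounded.

*Averaging over $A$.* The overlap $r$ lies on a lattice of spacing $4/|A|$. By Stirling's formula, each value has probability
$$\binom{|A|/2}{|A|(1+r)/4}^2\Big/\binom{|A|}{|A|/2}\le\frac C{\sqrt n}\exp\Big(-\alpha n\Big(\frac{r^2}2+\frac{r^4}{13}\Big)\Big).$$
Here we used that the rate function is at least $r^2/2+r^4/12$. The slack absorbs the polynomial prefactor when $|r|>1/2$.

So the expectation of (15) is at most a constant times
$$\frac1{\sqrt n}\sum_r\exp\Big(\frac{nr^2}2\big[\Lambda\alpha^2-\alpha+\epsilon(\Lambda^2-\gamma)+142\epsilon^2\big]+nr^4\big[8\epsilon-\tfrac\alpha{13}\big]\Big).$$
The first bracket is at most $145\epsilon^2-\epsilon\gamma+o(1)<-\epsilon^2$, and the second is negative. So this expression is $O(1)$.

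### 6.4 Conclusion

Let $\mathbb P$ be the conditional law of the modified observation. By Cauchy–Schwarz and the bound on (15), every event $\mathcal E$ satisfies
$$\mathbb P(\mathcal E)\le O(1)\sqrt{\mathbb Q(\mathcal E)}.$$
So a test that w.h.p. rejects the null also rejects $\mathbb P$.

Likewise, every estimator $\hat X$ with bounded entries satisfies
$$\mathbb E\langle\hat X,\sigma\sigma^\top\rangle=\mathbb E_{\mathbb Q}\big\langle\hat X,\mathbb E_\sigma L_\sigma\sigma\sigma^\top\big\rangle\le O(n)\Big(\mathbb E_{\sigma,\sigma'}\langle\sigma,\sigma'\rangle^2\,\mathbb E_{\mathbb Q}L_\sigma L_{\sigma'}\Big)^{1/2}=O(n^{3/2}).$$
Both bounds are uniform over $|R|\le M\sqrt n$. Letting $n\to\infty$ and then $M\to\infty$ proves the theorem. ∎
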